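\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\m}{\mathfrak m}
\newcommand{\bL}{\mathbf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\id}{id}

\title{Square Roots of the Curvature and Monsky's Conjecture on the Nodal Cubic}
\author{Claude}
\date{Autonomous unpublished manuscript}

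\begin{document}

\begin{abstract}
We prove Monsky's 2008 conjecture on the Hilbert--Kunz functions of the powers of a nodal cubic in characteristic two. It follows that $uv+x^3+y^3+xyz$ has Hilbert--Kunz multiplicity $\frac43+\frac{5}{14\sqrt7}$ and $F$-signature $\frac23-\frac{5}{14\sqrt7}$. We also give an explicit infinite family of hypersurfaces of degree three whose Hilbert--Kunz multiplicities, and likewise whose $F$-signatures, are transcendental and linearly independent over $\Qbar$. The proof iterates two operations on curved complexes that resemble constructions in Xiao's work on real link Floer homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Xiao}, Xiao compares several versions of real link Floer homology. The underlying objects are curved complexes over polynomial rings over $\F=\F_2$, so their differentials satisfy $\partial^2=\omega\cdot\id$. The comparison uses two algebraic devices. First, after one adjoins square roots of the variables, the curvature $\omega$ becomes the square of an element $\bL$, called the bounding chain \cite[Section~4.1]{Xiao}. Second, one can return from a variable $v$ to its square by separating the even and odd powers of $v$ in the differential. This is the main term in the formula for a type-changing quasi-stabilization \cite[Section~4.3.2]{Xiao}. In this paper, we iterate the Frobenius pushforward, which resembles these two steps, on complexes whose curvature is the equation of a nodal cubic, and thereby settle a problem in Hilbert--Kunz theory.

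Let $(\Lambda,\mathfrak n)$ be a complete local domain of dimension $d$ and characteristic $p$ with perfect residue field, and let $q=p^e$. The \emph{Hilbert--Kunz multiplicity} of $\Lambda$ is the limit of $q^{-d}\operatorname{length}(\Lambda/\mathfrak n^{[q]})$ \cite{Mon83}. The \emph{$F$-signature} is the limit of $q^{-d}a_q$, where $a_q$ is the largest rank of a free summand of the Frobenius pushforward $F^e_*\Lambda$ \cite{HL,Tucker}. For the hypersurface defined by a power series $f$, we denote these numbers by $\ehk(f)$ and $s(f)$.

From now on $p=2$. By the work of Han and Monsky \cite{HM}, the Hilbert--Kunz function of a sum of power series in disjoint sets of variables is determined by those of all powers of the summands. For $f\in\F[[x_1,\dots,x_d]]$ without constant term, the latter are recorded by
\[
\phi_f(a/q)=q^{-d}\dim_\F\F[[x_1,\dots,x_d]]/(x_1^q,\dots,x_d^q,f^a),\qquad 0\le a\le q,
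\]
a well-defined function on the dyadic rationals in $[0,1]$. In 2008, Monsky conjectured a formula for $\phi_H$, where
\[
H=x^3+y^3+xyz
\]
\cite{Mon08,Mon09a}. To state it, put $\epsilon(t)=t-t^2$. Define functions $\phi_0,\phi_1,\dots$ on the dyadic rationals in $[0,1]$ by $\phi_m(0)=\phi_m(1)=0$ and
\begin{align}
8\phi_m\Big(\frac t2\Big)&=(4m+3)t+
\begin{cases}\phi_{m+1}(t)&m\text{ even},\\ \phi_{m-1}(t)+\epsilon(t)&m\text{ odd},\end{cases}\label{eq:left}\\
8\phi_m\Big(\frac{1+t}2\Big)&=(4m+3)(1-t)+
\begin{cases}\phi_0(t)&m=0,\\ \phi_{m-1}(t)+\epsilon(t)&m>0\text{ even},\\ \phi_{m+1}(t)&m\text{ odd}.\end{cases}\label{eq:right}
\end{align}

In the first half of the paper, we prove the conjecture.

\begin{theorem}[Monsky's conjecture]\label{thm:main}
For every dyadic rational $t\in[0,1]$, we have $\phi_H(t)=t+\phi_0(t)$.
\end{theorem}

Over an algebraically closed field, every irreducible nodal cubic is projectively equivalent to $H=0$. So the theorem covers all such cubics in characteristic two. The values $\phi_H(1/q)$ were known from work of Pardue; see \cite{BC,Mon11}.

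Monsky proposed the conjecture as a likely source of an irrational Hilbert--Kunz multiplicity, and Tucker observed that it would also give an irrational $F$-signature \cite{Tucker}. Both values are now unconditional.

\begin{cor}\label{cor:sqrt7}
We have
\[
\ehk(uv+H)=\frac43+\frac5{14\sqrt7}\qquad\text{and}\qquad s(uv+H)=\frac23-\frac5{14\sqrt7}.
\]
\end{cor}

Brenner \cite{Brenner} proved by other methods that irrational Hilbert--Kunz multiplicities exist, and further examples have recently been obtained from abelian surfaces \cite{Abelian}. The value of $\ehk(uv+H)$ is still listed as conjectural in \cite{Meng}.

In the second half, we turn to transcendence. Assuming his conjecture, Monsky \cite{Mon09b} showed that a certain rational linear combination of Hilbert--Kunz multiplicities is transcendental. We prove a statement about individual rings.

\begin{theorem}\label{thm:transcendence}
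For $k\ge1$, consider the polynomial
\[
g_k=u_1v_1+\dots+u_kv_k+H(x_1,y_1,z_1)+H(x_2,y_2,z_2)
\]
over $\F$. The numbers $1,\ehk(g_1),\ehk(g_2),\dots$ are linearly independent over $\Qbar$. The same holds for $1,s(g_1),s(g_2),\dots$. In particular, every $\ehk(g_k)$ and every $s(g_k)$ is transcendental.
\end{theorem}

The idea behind Theorem~\ref{thm:main} is as follows. The number $q^3\phi_H(a/q)$ can be read from a complex with curvature $H$. This complex is built from a trivial one by two stabilization operations, one for each value of a binary digit of $a$. We compute the stabilizations on the normalization of the cone $H=0$. There, separating even and odd exponents cuts each module into short pieces and at most one long piece. Under each stabilization, the index of the long piece goes up or down by one (Proposition~\ref{prop:types}). So the digits of $a$ drive a walk on a half-line, and this walk produces the square root in Corollary~\ref{cor:sqrt7}.

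\begin{remark}
Our stabilizations resemble the two algebraic devices from \cite{Xiao}, where the bounding chain is credited to a discussion with Guth and Manolescu. No Floer theory is needed. Xiao adds $\bL$ to the differential in order to cancel the curvature, whereas we multiply half of the differential by $\bL$ in order to restore it.

In commutative algebra, the even--odd splitting is the Frobenius pushforward. The matrix factorizations $\sM(a,q)$ below appear in work of Alhazmy and Katzman \cite{AK}. Our string modules are special cases of those in the classifications of Drozd--Greuel \cite{DG} and Burban--Drozd \cite{BD}, but we do not use these classifications. Frobenius pullbacks of bundles on nodal curves were studied by Burban \cite{Burban}, and Monsky \cite{Mon11} used such bundles to treat the first power of $H$. The idea of reaching elliptic periods through a Hadamard product is due to Monsky \cite{Mon09b}.
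\end{remark}

\subsection{Organization}
Section~\ref{sec:curved} defines the two stabilizations and computes them on string modules. Theorem~\ref{thm:main} is proved in Section~\ref{sub:invariants} and illustrated in Section~\ref{sub:examples}. Corollary~\ref{cor:sqrt7} is deduced in Section~\ref{sub:sqrt7}, and Theorem~\ref{thm:transcendence} in Section~\ref{sub:transcendence}.

\section{Curved complexes for the nodal cubic}\label{sec:curved}

In this section, we express $\phi_H$ in terms of curved complexes and construct the complexes that will occur as summands.

\subsection{Basic setup}
Let $S=\F[[x,y,z]]$, with maximal ideal $\m$, and let $R=S/(H)$. For an $R$-module $M$, write $M^\vee=\Hom_R(M,R)$. We abbreviate maximal Cohen--Macaulay to MCM.

\begin{defn}
A \emph{curved complex} (or matrix factorization) of \emph{size} $n$ is a pair $\sM=(\partial_+,\partial_-)$ of $n\times n$ matrices over $S$ with $\partial_+\partial_-=\partial_-\partial_+=H\cdot\id$. It is \emph{reduced} if all entries lie in $\m$. We write $\cok\sM$ for the cokernel of $\partial_+$, and we put
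\[
\Sigma\sM=(\partial_-,\partial_+),\qquad \sM^\top=(\partial_+^\top,\partial_-^\top),\qquad \mathsf P=(H,1),\qquad \mathsf Q=(1,H).
\]
\end{defn}

Thus $\cok\mathsf P=R$ and $\cok\mathsf Q=0$. The following facts are standard and hold for every hypersurface \cite[Sections~5--6]{Eis}.

\begin{lem}\label{lem:standard}
\begin{enumerate}
\item Let $M$ be MCM and let $\pi\colon R^n\to M$ be surjective. There is a curved complex $\sM$ of size $n$ with $\cok\sM\cong M$ and $\cok\Sigma\sM\cong\ker\pi$. It is reduced if $\ker\pi\subset\m R^n$ and $M$ has no free summand.
\item Suppose that $\cok\sM\cong\cok\sM'$ and that the first matrix of $\sM'$ has entries in $\m$. Then $\sM\cong\sM'\oplus\mathsf Q^{\oplus j}$ for some $j\ge0$.
\item We have $\cok(\sM^\top)\cong(\cok\sM)^\vee$. In particular, $M^{\vee\vee}\cong M$ if $M$ is MCM.
\end{enumerate}
\end{lem}

\subsection{Square roots and stabilization}
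Let $\partial$ be a matrix over $S$. Taking the square root of each entry gives a matrix over $\F[[x^{1/2},y^{1/2},z^{1/2}]]$. For each of the three new variables $v$ in turn, put $V=v^2$ and make the replacement
\begin{equation}\label{eq:evenodd}
\sum_iv^i\partial_i\ \longmapsto\
\begin{bmatrix}\sum_iV^i\partial_{2i}&\sum_iV^i\partial_{2i+1}\\[2pt] \sum_iV^{i+1}\partial_{2i+1}&\sum_iV^i\partial_{2i}\end{bmatrix}
\end{equation}
of \cite[Section~4.3.2]{Xiao}. The result is a matrix $F_*\partial$ over $S$ of eight times the size.

The replacement \eqref{eq:evenodd} is restriction of scalars, written in the basis $\{v,1\}$. So $F_*$ preserves products, and it sends $f^2\cdot\id$ to $f\cdot\id$. If $\partial$ has cokernel $M$, then $F_*\partial$ has cokernel $F_*M$, which is $M$ with $f\in S$ acting as $f^2$. The transpose of $\left[\begin{smallmatrix}0&1\\V&0\end{smallmatrix}\right]$ is its conjugate by $\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$. Hence $F_*$ commutes with transposition, up to conjugation by a fixed permutation matrix.

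\begin{defn}
Let $\bL=F_*(H\cdot\id)$, so that $\bL^2=H\cdot\id$. The two \emph{stabilizations} of a curved complex $\sM=(\partial_+,\partial_-)$ are the curved complexes
\[
\Theta_0\sM=(F_*\partial_+,\ \bL\,F_*\partial_-),\qquad \Theta_1\sM=(\bL\,F_*\partial_+,\ F_*\partial_-).
\]
\end{defn}

Both operations respect isomorphisms, direct sums and transposes. Moreover,
\begin{equation}\label{eq:theta}
\cok\Theta_0\sM\cong F_*\cok\sM\qquad\text{and}\qquad\Theta_1=\Sigma\Theta_0\Sigma.
\end{equation}

\begin{lem}\label{lem:digits}
For $q=2^e$ and $0\le a<q$, let $\sM(a,q)=(F_*^e(H^a),F_*^e(H^{q-a}))$. Then
\[
\sM(0,1)=\mathsf Q,\qquad \sM(a,2q)=\Theta_0\sM(a,q),\qquad \sM(q+a,2q)=\Theta_1\sM(a,q).
\]
The minimal number of generators of $\cok\sM(a,q)$ is $q^3\phi_H(a/q)$.
\end{lem}
\begin{proof}
The recursions follow from $H\cdot\id=F_*^e(H^q)$. The cokernel is $F_*^e(S/H^a)$. Its quotient by $\m$ is $F_*^e\big(S/(x^q,y^q,z^q,H^a)\big)$, which has the stated dimension.
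\end{proof}

\subsection{String modules}
Let $T=\F[[X,Y]]$. For $c\in\Z/3$, let $T_c\subset T$ consist of the series all of whose monomials have degree $c$ modulo $3$. For $f\in T$, write
\[
f^X=f(\tau,0),\qquad f^Y=f(0,\tau)\qquad\text{in }\F[[\tau]]
\]
for the restrictions to the two axes. Since $H$ is irreducible, the substitution
\[
x=X^2Y,\qquad y=XY^2,\qquad z=X^3+Y^3
\]
embeds $R$ in $T_0$. Its image is
\begin{equation}\label{eq:R}
R=\{f\in T_0: f^Y=f^X\}.
\end{equation}
Indeed, the right side is a closed subring containing $x,y,z$. For $i\ge1$, both sides have dimension $3i$ in $(X,Y)$-degree $3i$.

We record two consequences of \eqref{eq:R}.
\begin{itemize}
\item[(a)] The map $f\mapsto f^X$ sends $R$ onto $\F[[\tau^3]]$, and $T_0=R+RX^3$.
\item[(b)] Every $T_0$-submodule of $R$ lies in $XYT_1$, and $XYT_1\subset R$.
\end{itemize}
For (b), note that $X^3f\in R$ forces $f^X=0$, and $Y^3f\in R$ forces $f^Y=0$. In particular, $R$ and $T_0$ have the same fraction field, and each $T_c$ is an MCM $R$-module of rank one.

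\begin{defn}
For $c\in\Z/3$ and $n\ge1$, the \emph{string module} $M_c(n)$ is the $R$-module
\[
M_c(n)=\{(f_1,\dots,f_n)\in T_c^{\oplus n}: f_j^Y=f_{j+1}^X\text{ for }1\le j<n\}.
\]
\end{defn}

This module has rank $n$, and $M_c(1)=T_c$. It is the kernel of an $R$-linear map $T_c^{\oplus n}\to\F[[\tau]]^{\oplus(n-1)}$, so it is MCM by the depth lemma.

\begin{lem}\label{lem:duals}
If $c\ne0$, then $M_c(n)$ has no free summand. Moreover,
\[
M_0(1)^\vee\cong M_1(1)\qquad\text{and}\qquad M_0(2)^\vee\cong M_2(2).
\]
\end{lem}
\begin{proof}
Every homomorphism $M_c(n)\to R$ has the form $(f_j)\mapsto\sum h_jf_j$, with $h_j$ in the fraction field of $T$. The module $M_c(n)$ contains $XYT_{c-2}$ in each coordinate. By (b), we get $h_jT_{c-2}\subset T_1$. Now $T_{c-2}$ contains a power of $X$ and a power of $Y$, and $T$ is factorial. Hence $h_j\in T_{-c}$. If $c\ne0$, the image of the homomorphism therefore contains no unit. This proves the first claim.

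By (b) again, $M_0(1)^\vee=XYT_1\cong M_1(1)$.

Finally, let $(h_1,h_2)$ define a homomorphism $M_0(2)\to R$. Evaluating it on $(X^3,0)$ and $(0,Y^3)$ gives $h_1=Yg_1$ and $h_2=Xg_2$, with $g_1,g_2\in T_2$. Evaluating it on $(1,1)$ gives $g_1^Y=g_2^X$, so $(g_1,g_2)\in M_2(2)$. Conversely, if $(g_1,g_2)\in M_2(2)$ and $(f_1,f_2)\in M_0(2)$, then $Yg_1f_1+Xg_2f_2$ lies in $R$ by \eqref{eq:R}.
\end{proof}

\begin{lem}\label{lem:syzygies}
There are exact sequences
\begin{gather*}
0\to M_0(1)\to R^2\to M_1(1)\to0,\\
0\to M_1(n+1)\to R^{2n+1}\to M_2(n)\to0\qquad(n\ge1).
\end{gather*}
In each of them, the first term maps into $\m$ times the second.
\end{lem}
\begin{proof}
For the first sequence, send $(a,b)\in R^2$ to $aX+bY$. We have $T_1=T_0X+T_0Y$, as well as $X^4=zX+yY$ and $X^3Y=xX$. So the map is onto by (a). An element of the kernel has the form $(Yg,Xg)$ with $g\in T_2$. Such a pair lies in $R^2$ exactly when $g\in XYT_0$.

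For the second sequence, define $\pi\colon R^{2n+1}\to M_2(n)$ by
\[
\pi(a_0,\dots,a_n;b_1,\dots,b_n)=\big(a_{j-1}X^2+b_jXY+a_jY^2\big)_{1\le j\le n}.
\]
The values lie in $M_2(n)$ because $a_j^Y=a_j^X$.

We check that $\pi$ is onto. Given an element of $M_2(n)$, we can use (a) to choose the $a_j$ so that all restrictions to the axes are matched. The remainder lies in $(XYT_0)^{\oplus n}$. By (a), it is now enough to obtain the vectors whose only nonzero coordinate, say the $j$th, is $XY$ or $X^4Y$. For the first, take $b_j=1$. For the second, take $a_{j-1}=x$, and also $b_{j-1}=y$ if $j>1$.

Now consider an element of $\ker\pi$. Restricting to the axes gives $a_{j-1}^X=0=a_j^Y$ for $1\le j\le n$. By \eqref{eq:R}, each of $a_0,\dots,a_n$ vanishes on both axes. Therefore
\[
a_j=XYg_j,\qquad b_j=X^2g_{j-1}+Y^2g_j
\]
for unique $g_0,\dots,g_n\in T_1$. Conversely, these formulas define an element of $\ker\pi$ whenever every $b_j$ lies in $R$. This condition reads $g_j^Y=g_{j-1}^X$, that is, $(g_n,\dots,g_0)\in M_1(n+1)$.

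In both sequences, the coordinates of an element of the kernel have no constant term. This gives the last claim.
\end{proof}

By Lemmas~\ref{lem:standard}, \ref{lem:duals} and \ref{lem:syzygies}, we obtain the following reduced curved complexes.

\begin{defn}\label{def:models}
Let $\mathsf O$ be the reduced complex of size $2$ with $\cok\mathsf O=M_1(1)$. For $n\ge1$, let $\mathsf A_n$ be the reduced complex of size $2n+1$ with $\cok\mathsf A_n=M_2(n)$, and let $\mathsf B_n=\Sigma\mathsf A_n$. Put $\mathsf B_0=\mathsf O$.
\end{defn}

The same lemmas give
\begin{equation}\label{eq:dictionary}
\begin{gathered}
\cok\mathsf B_n\cong M_1(n+1)\quad(n\ge0),\\
\cok\mathsf O^\top\cong M_0(1),\qquad \cok\mathsf A_2^\top\cong M_0(2),\qquad \Sigma\mathsf O\cong\mathsf O^\top.
\end{gathered}
\end{equation}

\subsection{Even--odd splitting of strings}
The next computation is the heart of the paper.

\begin{prop}\label{prop:splitting}
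There are isomorphisms of $R$-modules
\begin{align*}
F_*R&\cong R\oplus M_2(1)\oplus M_1(2),\\
F_*M_c(n)&\cong M_{-c}(n)\oplus M_{2-c}(1)^{\oplus n}\oplus M_{1-c}(2)^{\oplus(n-1)}\oplus M_{1-c}(1)^{\oplus2}.
\end{align*}
\end{prop}
\begin{proof}
Sort the monomials of $f\in T_c$ by the parities of their two exponents. This gives a unique expression
\[
f=\alpha^2+XY\beta^2+X\gamma^2+Y\delta^2,\qquad \alpha\in T_{-c},\quad\beta\in T_{2-c},\quad\gamma,\delta\in T_{1-c}.
\]
Multiplying $\alpha,\beta,\gamma,\delta$ by $h\in R$ multiplies $f$ by $h^2$. So we have an isomorphism of $R$-modules $F_*T_c\cong T_{-c}\oplus T_{2-c}\oplus T_{1-c}^{\oplus2}$. On the axes,
\[
f^X=(\alpha^X)^2+\tau(\gamma^X)^2,\qquad f^Y=(\alpha^Y)^2+\tau(\delta^Y)^2.
\]
Comparing even and odd powers of $\tau$, we see that $f_j^Y=f_{j+1}^X$ holds if and only if
\[
\alpha_j^Y=\alpha_{j+1}^X\qquad\text{and}\qquad\delta_j^Y=\gamma_{j+1}^X.
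\]
Thus $(\alpha_1,\dots,\alpha_n)$ ranges over $M_{-c}(n)$, and each of the $n-1$ pairs $(\delta_j,\gamma_{j+1})$ ranges over $M_{1-c}(2)$. There is no condition on $\beta_1,\dots,\beta_n$, on $\gamma_1$, or on $\delta_n$. This proves the second isomorphism.

For the first, take $c=0$. The condition $f^Y=f^X$ says that $\alpha\in R$ and $(\delta,\gamma)\in M_1(2)$, while $\beta\in T_2$ is arbitrary.
\end{proof}

\section{Proof of Monsky's conjecture}\label{sec:proof}

\subsection{Types of complexes}
Let $\Gamma$ be the free abelian group on symbols $P$, $Q$, $O$ and $A_n$, $B_n$ for $n\ge1$. Put $B_0=O$. Each symbol has the size of the corresponding curved complex, and we extend the size linearly to $\Gamma$.

\begin{defn}
Let $C\in\Gamma$ be a sum of symbols. A curved complex \emph{has type $C$} if it is isomorphic to the direct sum of the corresponding complexes, where any summand may be replaced by its transpose.
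\end{defn}

We will not need uniqueness of the type. Let $\Sigma$ be the involution of $\Gamma$ that exchanges $P$ with $Q$, exchanges $A_n$ with $B_n$ for $n\ge1$, and fixes $O$. Let $\theta$ be the endomorphism of $\Gamma$ that multiplies sizes by $8$ and is given modulo $\Z Q$ by $\theta Q\equiv0$ and
\begin{equation}\label{eq:rules}
\begin{aligned}
\theta P&\equiv P+A_1+B_1,\\
\theta A_n&\equiv B_{n-1}+nO+(n-1)A_2+2A_1&&(n\ge1),\\
\theta B_n&\equiv A_{n+1}+(n+3)O+nA_2&&(n\ge0).
\end{aligned}
\end{equation}

\begin{prop}\label{prop:types}
If $\sM$ has type $C$, then $\Sigma\sM$, $\Theta_0\sM$ and $\Theta_1\sM$ have types $\Sigma C$, $\theta C$ and $\Sigma\theta\Sigma C$, respectively.
\end{prop}
\begin{proof}
All three operations respect direct sums and transposes. So we may assume that $\sM$ is one of $\mathsf P$, $\mathsf Q$, $\mathsf A_n$, $\mathsf B_n$. The claim for $\Sigma$ follows from Definition~\ref{def:models} and \eqref{eq:dictionary}.

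By \eqref{eq:theta} and Proposition~\ref{prop:splitting}, we have $\cok\Theta_0\mathsf Q=0$ and
\begin{align*}
\cok\Theta_0\mathsf P&\cong R\oplus M_2(1)\oplus M_1(2),\\
\cok\Theta_0\mathsf A_n&\cong M_1(n)\oplus M_0(1)^{\oplus n}\oplus M_2(2)^{\oplus(n-1)}\oplus M_2(1)^{\oplus2},\\
\cok\Theta_0\mathsf B_n&\cong M_2(n+1)\oplus M_1(1)^{\oplus(n+1)}\oplus M_0(2)^{\oplus n}\oplus M_0(1)^{\oplus2}.
\end{align*}
By \eqref{eq:dictionary}, these are the cokernels of complexes whose types are the right sides of \eqref{eq:rules}. Lemma~\ref{lem:standard}(2) then determines $\Theta_0\sM$ up to copies of $\mathsf Q$, and the size fixes their number. The claim for $\Theta_1$ follows from \eqref{eq:theta}.
\end{proof}

\subsection{Numerical invariants}\label{sub:invariants}
Define homomorphisms $r,\nu,\kappa_m,\kappa'_m\colon\Gamma\to\Z$, for $m\ge0$, by the following table.
\[
\begin{array}{c|cccc}
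&P&Q&A_n\ (n\ge1)&B_n\ (n\ge0)\\ \hline
r&1&0&n&n+1\\
\nu&0&0&1&1\\
\kappa_m&0&0&(m+1)(n+1)&mn+\max(n,m+1)\\
\kappa'_m&0&0&mn+\max(n,m+1)&(m+1)(n+1)
\end{array}
\]
Then $\nu\Sigma=\nu$ and $\kappa_m\Sigma=\kappa'_m$, and $r+r\Sigma$ is the size. The function $r+\kappa_0$ vanishes on $Q$ and equals the size on every other symbol. Since $\mathsf A_n$ and $\mathsf B_n$ are reduced, it follows that
\begin{equation}\label{eq:generators}
\text{if $\sM$ has type $C$, then $\cok\sM$ is minimally generated by $r(C)+\kappa_0(C)$ elements.}
\end{equation}

\begin{lem}\label{lem:identities}
The following identities hold on $\Gamma$:
\begin{enumerate}
\item $r\theta=4r$ and $\nu\theta=2\nu+2r$;
\item $\kappa_m\theta=\kappa'_{m+1}+(4m+3)r$ for $m\ge0$;
\item $\kappa'_m\theta=\kappa_{m-1}+\nu+(4m+3)r$ for $m\ge1$;
\item $\kappa'_0\theta=\kappa'_0+3r$.
\end{enumerate}
\end{lem}
\begin{proof}
All the functions vanish on $Q$, so we may compute with \eqref{eq:rules}. On $\theta P$, $\theta A_n$ and $\theta B_n$, the function $r$ takes the values $4$, $4n$ and $4n+4$. The function $\nu$ takes the values $2$, $2n+2$ and $2n+4$. This proves (1).

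The values of $\kappa_m$ on $O,A_1,A_2,B_1$ are $m+1$, $2m+2$, $3m+3$, $2m+1$. Hence $\kappa_m(\theta P)=4m+3$ and
\begin{align*}
\kappa_m(\theta A_n)&=m(n-1)+\max(n-1,m+1)+(m+1)(4n+1)\\
&=(m+1)n+\max(n,m+2)+(4m+3)n,\\
\kappa_m(\theta B_n)&=(m+1)(5n+5)=(m+2)(n+1)+(4m+3)(n+1).
\end{align*}
This proves (2).

For $m\ge1$, the values of $\kappa'_m$ on $O,A_1,A_2,B_1$ are $m+1$, $2m+1$, $3m+1$, $2m+2$. Hence $\kappa'_m(\theta P)=4m+3$ and
\begin{align*}
\kappa'_m(\theta A_n)&=2n(m+1)+(n-1)(3m+1)+2(2m+1)\\
&=m(n+1)+1+(4m+3)n,\\
\kappa'_m(\theta B_n)&=m(n+1)+\max(n+1,m+1)+(n+3)(m+1)+n(3m+1)\\
&=(m-1)n+\max(n,m)+1+(4m+3)(n+1).
\end{align*}
This proves (3).

Finally, $r-\kappa'_0$ is the coefficient of $P$, and $\theta$ preserves this coefficient. Together with (1), this gives (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both sides equal $1$ at $t=1$. For $0\le a<q$, define $C(a,q)\in\Gamma$ by
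\[
C(0,1)=Q,\qquad C(a,2q)=\theta C(a,q),\qquad C(q+a,2q)=\Sigma\theta\Sigma C(a,q).
\]
This element has size $q^3$. By Lemma~\ref{lem:digits} and Proposition~\ref{prop:types}, the complex $\sM(a,q)$ has type $C(a,q)$.

Let $\lambda_m=\kappa_m$ for even $m$ and $\lambda_m=\kappa'_m$ for odd $m$. We claim that, for $C=C(a,q)$ and $t=a/q$,
\begin{equation}\label{eq:claim}
r(C)=q^3t,\qquad \nu(C)=q^3\epsilon(t),\qquad \lambda_m(C)=q^3\phi_m(t)\quad(m\ge0).
\end{equation}
The first equality is equivalent to $r\Sigma(C)=q^3(1-t)$. For $q=1$, all terms in \eqref{eq:claim} vanish. Assume that \eqref{eq:claim} holds for $C$. We prove it for $\theta C$ and $\Sigma\theta\Sigma C$, whose parameters are $t/2$ and $(1+t)/2$.

The statements about $r$ and $\nu$ follow from Lemma~\ref{lem:identities}(1), because
\[
8\epsilon\Big(\frac t2\Big)=2\epsilon(t)+2t,\qquad 8\epsilon\Big(\frac{1+t}2\Big)=2\epsilon(t)+2(1-t).
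\]
Parts (2)--(4) of the same lemma, together with $\kappa_m\Sigma=\kappa'_m$, give
\begin{align*}
\lambda_m\theta&=(4m+3)r+\begin{cases}\lambda_{m+1}&m\text{ even},\\ \lambda_{m-1}+\nu&m\text{ odd},\end{cases}\\
\lambda_m\Sigma\theta\Sigma&=(4m+3)r\Sigma+\begin{cases}\lambda_0&m=0,\\ \lambda_{m-1}+\nu&m>0\text{ even},\\ \lambda_{m+1}&m\text{ odd}.\end{cases}
\end{align*}
Evaluated on $C$, the right sides are $q^3$ times those of \eqref{eq:left} and \eqref{eq:right}. This completes the induction.

Now Lemma~\ref{lem:digits}, \eqref{eq:generators} and \eqref{eq:claim} give
\[
q^3\phi_H(t)=r(C)+\lambda_0(C)=q^3\big(t+\phi_0(t)\big).\qedhere
\]
\end{proof}

\subsection{Examples}\label{sub:examples}

\begin{example}
The rules \eqref{eq:rules} give
\begin{align*}
C(1,2)&=P+Q+A_1+B_1,\\
C(1,4)&=P+29Q+6O+3A_1+B_1+2A_2,\\
C(3,8)&=29P+137Q+42O+37A_1+29B_1+10A_2+2A_3.
\end{align*}
The colength of $(x^q,y^q,z^q,H^a)$ is $q^3$ minus the coefficient of $Q$. For $q=8$ and $a=1,\dots,7$, the colengths are $145$, $280$, $375$, $448$, $483$, $504$, $511$. The values $7$, $35$, $145$ for $a=1$ and $q=2,4,8$ agree with Pardue's formula.
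\end{example}

\begin{remark}
Characteristic two is essential to this argument. In characteristic $p$ there are $p$ stabilizations, one for each digit. Only those for the digits $0$ and $p-1$ reduce to pushforwards of $R$-modules as in \eqref{eq:theta}. We make no claim about odd $p$.
\end{remark}

\section{Hilbert--Kunz multiplicities and $F$-signatures}\label{sec:applications}

In this section, we derive the two applications. The lemmas in Section~\ref{sub:blocks} are known (compare \cite{HM,HL}), and the calculation in Section~\ref{sub:sqrt7} follows Monsky \cite{Mon08,Mon09a}. We include short proofs in the form needed for Theorem~\ref{thm:transcendence}.

\subsection{Odd Jordan blocks}\label{sub:blocks}
Let $f\in\F[[x_1,\dots,x_d]]$ have no constant term, and let $q=2^e$. Let $N_e(f)$ be the number of Jordan blocks of odd size for multiplication by $f$ on $\F[[x_1,\dots,x_d]]/(x_1^q,\dots,x_d^q)$. The number of blocks of size greater than $a$ is $q^d\big(\phi_f(\frac{a+1}q)-\phi_f(\frac aq)\big)$. Therefore
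\begin{equation}\label{eq:N}
N_e(f)=q^d\sum_{a=0}^{q-1}(-1)^a\Big(\phi_f\big(\tfrac{a+1}q\big)-\phi_f\big(\tfrac aq\big)\Big).
\end{equation}

\begin{lem}\label{lem:multiplicative}
If $f$ and $g$ involve disjoint sets of variables, then $N_e(f+g)=N_e(f)N_e(g)$.
\end{lem}
\begin{proof}
Let $N(a,b)$ be the number of odd blocks of $Z=X+Y$ on $W_{a,b}=\F[X,Y]/(X^a,Y^b)$. We must show that $N(a,b)$ is $1$ if $ab$ is odd and $0$ otherwise. This is clear if $ab\le1$. So we use induction on $a+b$ and assume $a\ge b\ge1$ and $a\ge2$.

Choose a power $q'$ of two with $q'/2<a\le q'$. There is an exact sequence of $\F[Z]/(Z^{q'})$-modules
\[
0\to W_{q'-a,b}\to W_{q',b}\to W_{a,b}\to0.
\]
Its middle term $\F[Z,Y]/(Z^{q'},Y^b)$ is free. Hence, for $0<i<q'$, the blocks of size $i$ in the last term correspond to the blocks of size $q'-i$ in the first. As $q'$ is even, $N(a,b)=N(q'-a,b)$. Finally, $q'-a$ is smaller than $a$ and has the same parity.
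\end{proof}

\begin{lem}\label{lem:uv}
We have $N_e(uv)=2^e$. If $f\in\F[[x_1,\dots,x_d]]$ is nonzero of order at least two, then
\[
\ehk(uv+f)=\sum_{e\ge0}2^{-(d+1)e}N_e(f)\qquad\text{and}\qquad s(uv+f)=2-\ehk(uv+f).
\]
\end{lem}
\begin{proof}
On $\F[u,v]/(u^q,v^q)$, multiplication by $uv$ has one block of size $q$ and two blocks of each size $1,\dots,q-1$. This gives the first claim.

Let $\Lambda$ be the hypersurface ring of $uv+f$, and let $\ell_e$ be the colength of the $q$th Frobenius power of its maximal ideal. A block of $uv$ of size $a$ contributes $q^d\phi_f(a/q)$ to $\ell_e$. So
\[
\ell_e=q^d\sum_{a=0}^{q-1}\Big(\phi_f\big(\tfrac aq\big)+\phi_f\big(\tfrac{a+1}q\big)\Big).
\]
Comparing with \eqref{eq:N}, we find $\ell_e-2^{d+1}\ell_{e-1}=N_e(f)$ for $e\ge1$. Also $\ell_0=N_0(f)=1$. Since $\dim\Lambda=d+1$, the formula for $\ehk$ follows.

The ring $\Lambda$ has multiplicity two. Its singular locus lies in $u=v=f=0$, so it is a normal domain. Write $F_*^e\Lambda=\Lambda^{a_q}\oplus M$, where $M$ has no free summand. Suppose that $M$ has rank $\rho$ and needs $n$ generators. By Lemma~\ref{lem:standard}(1), its first syzygy has rank $n-\rho$ and also needs $n$ generators. The number of generators of an MCM module is at most its multiplicity. Thus $n\le2\rho$ and $n\le2(n-\rho)$, so $n=2\rho$. We conclude that $\ell_e=a_q+2(q^{d+1}-a_q)$, which gives the formula for $s$.
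\end{proof}

\subsection{The quadratic irrationality}\label{sub:sqrt7}

\begin{prop}\label{prop:series}
We have
\[
\sum_{e\ge0}N_e(H)w^e=\frac1{1-4w}+h(w),\qquad\text{where}\quad h(w)=\frac{2w(1-6w)}{(1-2w)(1-4w)}\sqrt{\frac{1+2w}{1-2w}}.
\]
The first coefficients are $1,6,20,52,136,364$.
\end{prop}
\begin{proof}
For a function $\phi$ and $e\ge1$, let $n_e(\phi)$ be the right side of \eqref{eq:N} with $d=3$ and $\phi$ in place of $\phi_f$. It vanishes on affine functions, and
\[
n_{e+1}(\phi)=n_e\Big(8\phi\big(\tfrac t2\big)+8\phi\big(\tfrac{1+t}2\big)\Big).
\]
In particular, $n_e(\epsilon)=4^e$. Also $n_1(\phi_m)=16\phi_m(\frac12)=8m+6$. By Theorem~\ref{thm:main}, $N_e(H)=n_e(\phi_0)$ for $e\ge1$.

Put $G_m=\sum_{e\ge1}n_e(\phi_m)w^e$ and $K=4w/(1-4w)$. Adding \eqref{eq:left} and \eqref{eq:right} gives
\[
G_m=w(8m+6+G_{m+1}+G_{m-1}+K)\quad(m\ge1),\qquad G_0=w(6+G_1+G_0).
\]
These equations determine the coefficients recursively, so it is enough to exhibit a solution. Let $\psi$ be the power series with $\psi=w(1+\psi^2)$. For any series $b$, the expressions
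\[
G_m=\frac K2+\frac{(8m+4)w}{1-2w}+b\psi^m
\]
satisfy the first equation for every integer $m$. They satisfy the second if $G_{-1}+K=G_0$, that is, if
\[
b=\frac{\psi}{1-\psi}\Big(\frac{8w}{1-2w}-K\Big).
\]
Let $\sigma=(1+\psi)/(1-\psi)$. Then $\sigma^2=(1+2w)/(1-2w)$ and $2\psi/(1-\psi)=\sigma-1$. Therefore
\[
G_0=K+\sigma\Big(\frac{4w}{1-2w}-\frac K2\Big)=K+h(w).
\]
Adding $N_0(H)=1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sqrt7}]
By Lemma~\ref{lem:uv}, $\ehk(uv+H)$ is the value of the series in Proposition~\ref{prop:series} at $w=1/16$. This value is $\frac43+\frac5{42}\cdot\frac3{\sqrt7}$. The same lemma gives the $F$-signature.
\end{proof}

\subsection{Transcendence}\label{sub:transcendence}
Fix $k\ge1$ and put $w=2^{-k-6}$. Write $h(\zeta)=\sum h_e\zeta^e$; this series converges for $|\zeta|<1/4$. By Lemmas~\ref{lem:multiplicative} and \ref{lem:uv},
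\begin{equation}\label{eq:hadamard}
\ehk(g_k)=\sum_{e\ge0}N_e(H)^2w^e=\frac1{1-16w}+2h(4w)+\sum_{e\ge0}h_e^2w^e.
\end{equation}
For instance, $\ehk(g_1)=1.307026\ldots$. The first two terms on the right are algebraic. By Cauchy's formula, the last term is
\[
\frac1{2\pi i}\oint_{|\zeta|=\sqrt w}h(\zeta)\,h(w/\zeta)\,\frac{d\zeta}\zeta .
\]

Let $E_k$ be the smooth projective curve over $\Qbar$ with equation
\[
\eta^2=\frac{(1+2\zeta)(\zeta+2w)}{(1-2\zeta)(\zeta-2w)}.
\]
It is a double cover of the $\zeta$-line branched at $\pm\frac12$ and $\pm2w$, so it has genus one. The integrand above is the rational form
\[
\xi_k=\frac{4w(1-6\zeta)(\zeta-6w)}{(1-2\zeta)(1-4\zeta)(\zeta-2w)(\zeta-4w)}\,\eta\,d\zeta
\]
on $E_k$. The circle $|\zeta|=\sqrt w$ encloses exactly two branch points. So it lifts to a loop $\gamma_k$ whose class in $H_1(E_k(\C),\Z)$ is nonzero. We have shown that
\begin{equation}\label{eq:period}
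\ehk(g_k)-\frac1{2\pi i}\int_{\gamma_k}\xi_k\in\Qbar .
\end{equation}

Call a rational $1$-form on a curve over $\Qbar$ \emph{elementary} if it equals $df_0+\sum_j\alpha_j\,df_j/f_j$ for some rational functions $f_j$ and constants $\alpha_j\in\Qbar$.

\begin{lem}\label{lem:curves}
The form $\xi_k$ is not elementary, and the curves $E_1,E_2,\dots$ are pairwise non-isogenous.
\end{lem}
\begin{proof}
The form $\xi_k$ changes sign under $\eta\mapsto-\eta$, so its residues at the ramification points vanish. Its other poles are simple and lie over $\zeta=\frac14$ and $\zeta=4w$. Let $p_\pm$ be the two points over $\frac14$, with residues $\pm\varrho\ne0$, and put $D=p_+-p_-$.

The involution $\iota(\zeta,\eta)=(w/\zeta,\eta)$ satisfies $\iota^*\xi_k=-\xi_k$. So the residue divisor of $\xi_k$ is $\varrho\,(D-\iota D)$. Since $\iota$ has fixed points, it acts as $-1$ on $\Pic^0(E_k)$. The residue divisor therefore has class $2\varrho\otimes[D]$ in $\Qbar\otimes_\Z\Pic(E_k)$. For an elementary form, this class is zero. Hence it suffices to show that $[D]$ is not torsion.

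Put $n=k+3\ge4$ and $Z=\zeta/2w$. Then $E_k$ is isomorphic over $\Qbar$ to
\[
W^2=(Z^2-1)(Z^2-4^{n+1}),
\]
and $p_\pm$ are the points with $Z=2^n$. Let $\ell\ne3$ be a prime dividing $4^n-1$. Then $\ell$ does not divide $2(4^{n+1}-1)$, so this curve has good reduction at $\ell$. At any place above $\ell$, the points $p_+$ and $p_-$ have the same reduction. If $[D]$ is torsion, its order is therefore a power of $\ell$ \cite[Proposition~VII.3.1]{Sil}.

There are at least two such primes $\ell$. Indeed, $2^n-1$ and $2^n+1$ are coprime, and neither is a power of $3$. The first is $7$ modulo $8$. If the second were $3^j$, then $j$ would be even and both $3^{j/2}\pm1$ would be powers of $2$, which forces $n=3$. So if $[D]$ is torsion, then $[D]=0$. This is impossible, because $p_+\ne p_-$ and $E_k$ has genus one.

For the second claim, note that $E_k$ has Legendre parameter $\big((2^{n+1}-1)/(2^{n+1}+1)\big)^2$. So the odd primes at which it does not have potentially good reduction are the prime divisors of $4^{n+1}-1$. This set is an isogeny invariant \cite[Chapter~VII]{Sil}. By the Bang--Zsigmondy theorem, $4^{n+1}-1$ has a prime factor that divides no $4^j-1$ with $1\le j\le n$. Hence the sets differ for different $k$.
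\end{proof}

We will use two published results. The first is W\"ustholz's analytic subgroup theorem \cite{Wus}, in the form of \cite[Theorem~6.2]{HW}.

\begin{theorem}\label{thm:AST}
Let $J$ be a connected commutative algebraic group over $\Qbar$, and let $u\in\Lie J(\C)$ satisfy $\exp(u)\in J(\Qbar)$. Let $\omega$ be an invariant $1$-form on $J$, defined over $\Qbar$, with $\omega(u)=0$. Then there is a connected algebraic subgroup $G\subset J$ over $\Qbar$ such that $u\in\Lie G(\C)$ and $\omega$ is the pullback of an invariant form on $J/G$.
\end{theorem}

The second is Rosenlicht's construction of the generalized Jacobian \cite[Chapter~V]{Serre}.

\begin{theorem}\label{thm:jacobian}
Let $\xi$ be a rational $1$-form on a smooth projective curve $E$ over $\Qbar$, and let $U\subset E$ be the complement of its poles. There is a commutative extension $J$ of the Jacobian of $E$ by a connected affine group, and a morphism $U\to J$ lifting an Abel--Jacobi map, such that $\xi$ is the pullback of an invariant form on $J$. All these data are defined over $\Qbar$.
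\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:transcendence}]
By Lemma~\ref{lem:uv}, $s(g_k)=2-\ehk(g_k)$. So it suffices to treat the Hilbert--Kunz multiplicities. Suppose that $\sum_{k\in I}\beta_k\ehk(g_k)$ is algebraic, where $I$ is finite and nonempty and each $\beta_k$ is a nonzero algebraic number. By \eqref{eq:period},
\[
\sum_{k\in I}\int_{\gamma_k}\beta_k\xi_k=2\pi i\,\alpha\qquad\text{for some }\alpha\in\Qbar.
\]
Put $\xi_k'=\beta_k\xi_k-\frac{\alpha}{|I|}\frac{d\zeta}\zeta$. Then $\sum_k\int_{\gamma_k}\xi'_k=0$. By Lemma~\ref{lem:curves}, no $\xi_k'$ is elementary.

Apply Theorem~\ref{thm:jacobian} to each $\xi_k'$ to get a group $J_k$ with an invariant form $\omega_k$. Let $J=\prod_{k\in I}J_k$ and $\omega=\sum_k\omega_k$. The loops $\gamma_k$ define an element $u$ of $\pi_1(J(\C))=\ker\exp\subset\Lie J(\C)$, and $\omega(u)=0$. Let $G\subset J$ be the subgroup given by Theorem~\ref{thm:AST}.

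Each $\gamma_k$ is nonzero in $H_1(E_k(\C),\Z)$. So the image of $G$ in $\prod_k\Pic^0(E_k)$ is an abelian subvariety whose projection to every factor is nonzero. The factors are pairwise non-isogenous, so this image is the whole product. Hence $J/G$ is a quotient of the affine part of $J$. It is therefore a product of copies of $\mathbb G_m$ and $\mathbb G_a$.

Every invariant form on such a group is a linear combination of differentials and logarithmic differentials of the coordinates. Pulling back along $E_k\dashrightarrow J_k\to J\to J/G$, we find that $\xi'_k$ is elementary. This contradiction proves the theorem.
\end{proof}

\end{document}
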